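\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{algorithm,algorithmic}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\alg}{\textsc{SparsePath}\xspace}

\begin{document}

\title{\Large High-Precision $\ell_1$ Regression and Linear Programming\\ in Smoothed Input-Sparsity Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Randomized preconditioning and weighted sampling solve an $n\times d$ least absolute deviations problem in time nearly linear in $\nnz(A)$, plus $\poly(d/\epsilon)$. Interior point methods depend only logarithmically on $1/\epsilon$, and they also handle the hinge loss and linear programming, but their leading term is $\sqrt d\,\nnz(A)$ or $nd$. We show that the two kinds of guarantee can be had together once the nonzero entries of $A$ carry relative noise.
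\begin{compactitem}
\item We propose \alg, a path-following algorithm that minimizes $c^\top x+\|Ax-b\|_1$ over a convex body. This covers constrained $\ell_1$ regression, hinge loss minimization and linear programming.
\item If the nonzero entries of an arbitrary matrix are multiplied by independent uniform factors in $[1-\sigma,1+\sigma]$, then \alg solves the resulting problem to additive error $\epsilon$ in time $\tO(\nnz(A)/\sigma+\poly(d))$. Here $\tO$ hides factors polylogarithmic in $n$, $d$, $1/\epsilon$ and the magnitude of the data. For constant $\sigma$ this is input-sparsity time, for every sparsity pattern.
\item Hence every instance can be solved to componentwise backward error $\sigma$ in the same time, with no polynomial dependence on a width or a condition number.
\item Without any noise, \alg runs in time $\tO(\sqrt{nd\cdot\nnz(A)}+\poly(d))$. This improves both leading terms above at every intermediate density.
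\end{compactitem}
Whether input-sparsity time is possible for all unperturbed matrices remains open.
\end{abstract}

\section{Introduction}

A basic aim of randomized linear algebra (RLA) is to solve an overdetermined problem in about the time needed to read it. For least squares this is possible at high precision~\cite{CW13}. Here we study piecewise linear objectives, for which it is known only at low precision, and only for some losses.

Let $A\in\R^{n\times d}$ with $n\gg d$, and let $\Z\subset\R^d$ be a convex body. Our problem is
\begin{equation}\label{eq:main}
 \min_{x\in\Z} f(x)=c^\top x+\|Ax-b\|_1 .
\end{equation}
The case $c=0$ is constrained $\ell_1$ regression. Since $\max(r,0)=(|r|+r)/2$, the linear term also lets us express quantile regression, the hinge loss and, through a penalty, linear programs with $n$ constraints.

Yang, Chow, R\'e and Mahoney~\cite{YCRM16} combined randomized preconditioning with weighted stochastic gradient descent (SGD). Their algorithm \textsc{pwSGD} solves the case $c=0$ to relative error $\epsilon$ in time $O(\nnz(A)\log n+\poly(d)/\epsilon^2)$. Two things are beyond its reach. One is high precision. The other is the hinge loss, whose total sensitivity can be exponential in $d$, as they showed. Interior point methods have neither limitation, but their leading term is $\sqrt d\,\nnz(A)$~\cite{LS15} or $nd$~\cite{BLSS20,BLL21}. The natural common goal is time $\tO(\nnz(A)+\poly(d))$ with polylogarithmic dependence on $1/\epsilon$.

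We reach this goal in a smoothed model, where the matrix is arbitrary except that its nonzero entries are perturbed by a fixed percentage. We do not reach it in the worst case, although we improve the known bounds there too.

\subsection{Overview of our main algorithm}

\alg follows a central path for \eqref{eq:main} without evaluating $Ax$ at most of its steps. Each step solves a small problem with three parts: a few rows that are kept exactly, a weighted sample of the others, and a linear correction built from stored residuals. Randomized preconditioners decide which rows are kept exactly. All of this takes time $\tO(\nnz(A)+\poly(d))$ on every input.

What remains is to find the rows whose stored residuals have gone stale. We do so by sampling individual entries of $A$. The cost of this search depends on how much cancellation occurs in the inner products $a_i^\top h$, where $h$ is a displacement of the iterate. Relative noise limits the cancellation for all $h$ at once. For unperturbed matrices we search by hashing rows instead. Table~\ref{tab:main} compares the resulting bounds with earlier ones.

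\begin{table}[ht]
\centering\small
\begin{tabular}{c|cc}
solver & inputs & complexity\\ \hline
\textsc{pwSGD}~\cite{YCRM16} & $c=0$, relative error & $O(\nnz(A)\log n+\poly(d)/\epsilon^2)$\\
inverse maintenance~\cite{LS15} & worst case & $\tO(\sqrt d\,\nnz(A)+d^{2.5})$\\
robust interior point~\cite{BLL21} & worst case & $\tO(nd+d^{2.5})$\\ \hline
\alg & worst case & $\tO(\sqrt{nd\cdot\nnz(A)}+\poly(d))$\\
\alg & relative noise $\sigma$ & $\tO(\nnz(A)/\sigma+\poly(d))$\\
\alg & worst case, backward error $\sigma$ & $\tO(\nnz(A)/\sigma+\poly(d))$
\end{tabular}
\caption{\small Running times for tall $\ell_1$ regression and linear programming. All rows but the first are polylogarithmic in $1/\epsilon$. Our additive polynomial has high degree, so our improvements concern $n\ge\poly(d)$.}
\label{tab:main}
\end{table}

\subsection{Connection to related algorithms}

The closest earlier work is that of van den Brand, Lee, Sidford and Song~\cite{BLSS20}. From it we take the plan of maintaining approximate slacks by heavy-hitter queries over dyadic time windows. Their data structures are designed to spend $\tO(d)$ time per row. We must spend time proportional to the number of nonzeros in the row, which leads us to a different step and a different preconditioner.

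Keeping the doubtful rows and collapsing the others into a linear term goes back to Portnoy and Koenker~\cite{PK97}. Our correction term is a control variate, as in SVRG~\cite{JZ13}. Testing all rows against a small random sample comes from Clarkson~\cite{Cla95} and Cohen et al.~\cite{CLM15}. Sampling entries to locate large inner products goes back to Cohen and Lewis~\cite{CL99}, and our hashing is CountSketch~\cite{CCF02} with the standard bit-by-bit decoding. Perturbations that preserve zeros were proposed in smoothed analysis~\cite{ST04,SST06}.

\subsection{Main contributions}

\begin{compactitem}
\item We reduce the high-precision solution of \eqref{eq:main} to a search problem, with overhead $\tO(\nnz(A)+\poly(d))$ on every input (Proposition~\ref{prop:reduction}). The reduction uses leverage scores that remain valid when a small fraction of the rows is ignored (Lemma~\ref{lem:lev}).
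\item We prove that relative noise limits cancellation uniformly over all points and directions (Proposition~\ref{prop:noise}). This gives the bound $\tO(\nnz(A)/\sigma+\poly(d))$ (Theorem~\ref{thm:smooth}). To our knowledge it is the first high-precision input-sparsity bound for these problems that allows an arbitrary sparsity pattern.
\item We deduce a backward error guarantee for all inputs (Corollary~\ref{cor:back}) and prove a new worst-case running time (Theorem~\ref{thm:worst}).
\end{compactitem}

\subsection{Other prior related work}

Lewis weight sampling~\cite{CP15} and its combination with SGD~\cite{DLS18} improve the additive term for $\ell_1$ regression, which remains polynomial in $1/\epsilon$. For fixed $1<p<\infty$, $\ell_p$ regression can be solved to high precision in input-sparsity time~\cite{BCLL18,JLLS24}. Those results do not extend to $p=1$. Clarkson's algorithm~\cite{Cla95} solves linear programs with $O(d)$ passes over the constraints. Liu et al.~\cite{LPTWY25} extend the leading term $nd$ to empirical risk minimization, and Dong et al.~\cite{DJLPY22} obtain a nearly linear number of subgradient queries for decomposable objectives, though not nearly linear time. Entry sampling also underlies the coordinate methods of Carmon et al.~\cite{CJST20}, whose running times are polynomial in $1/\epsilon$.

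\section{Preliminaries}

We write $a_i$ for the $i$-th row of $A$, $s_i$ for its number of nonzeros, and $r_i(x)=a_i^\top x-b_i$ for its residual. Zero rows are discarded. The entrywise product of two vectors is $a\circ h$.

We are given $\epsilon\in(0,1]$ and $M\ge2$. All entries of $A$, $b$ and $c$ have absolute value at most $M$. The body $\Z$ contains the Euclidean ball of radius $1/M$ about the origin, lies in the ball of radius $M$, and has a separation oracle that runs in $\poly(d)$ time. Put $L=\log(ndM/\epsilon)$. The notation $\tO$ hides powers of $L$. We count operations on a real RAM that can take logarithms and draw uniform and Gaussian variables.

Rows are weighted according to the cost of reading them:
\[
 w_i=s_i+\nnz(A)/n,\qquad N=\sum_i w_i=2\nnz(A),\qquad \pi_i=w_i/N .
\]
The \emph{mass} of a set $I$ of rows is $\pi(I)=\sum_{i\in I}\pi_i$.

Let $P=C_1dL$, let $T$ be the least power of $8$ that is at least $P^{C_0}$, and let $\theta=1/(16\log_2T)$. The absolute constant $C_0\ge20$ is chosen first, and then $C_1$ is chosen sufficiently large. Thus $T=\poly(d,L)$, and $P$ exceeds any needed constant multiple of $d\log(nT)$. \emph{With high probability} means with failure probability at most $(nT)^{-5}$.

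\begin{definition}[$\sigma$-perturbed instance]\label{def:pert}
Fix any matrix $A^0$ with entries of absolute value at most $M/2$, any vector $b$, and $0<\sigma\le1/2$. The instance is \emph{$\sigma$-perturbed} if $A_{ij}=A^0_{ij}(1+\sigma\xi_{ij})$, where the $\xi_{ij}$ are independent and uniform on $[-1,1]$. The vector $c$ and the body $\Z$ may be chosen after $A$ is drawn.
\end{definition}

Besides standard concentration bounds and the ellipsoid method, we use two published facts.
\begin{compactitem}
\item[(F1)] A log-concave or constant real random variable $X$ with $\E|X|>0$ satisfies $\Pr[|X|\le t]=O(t/\E|X|)$ for all $t>0$. This is the degree-one case of the Carbery--Wright inequality~\cite{CW01}.
\item[(F2)] Given $k$ vectors in $\R^d$, one can find in $k\poly(d)$ time a linearly independent subset such that all $k$ vectors are combinations of it with coefficients in $[-2,2]$. Such a subset is an approximate barycentric spanner~\cite{AK08}.
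\end{compactitem}

\subsection{Preconditioning}

An ordinary leverage score bounds one entry of $Ah$ by a norm of $Ah$. The scores below bound it by a quantile. They therefore stay valid when a small mass of rows is rescaled, and need to be recomputed only rarely.

\begin{lemma}[robust leverage scores]\label{lem:lev}
Let $\bar\rho_1,\dots,\bar\rho_n>0$ and $T^{-2}\le\alpha\le1/20$. Given a sampler for $\pi$, one can build in $\poly(d,L)$ time a structure that defines scores $\Lambda_i\in[0,\infty]$, each computable in $\tO(s_i)$ time. With high probability:
\begin{compactenum}[(a)]
\item For all $h\in\R^d$ and $q>0$, if $\pi\{j:|a_j^\top h|>q\bar\rho_j\}\le\alpha$, then $|a_i^\top h|\le q\Lambda_i$ for every $i$.
\item $\pi\{i:\Lambda_i>P\bar\rho_i\}\le P\alpha$.
\end{compactenum}
\end{lemma}

\section{A connection to path following}\label{sec:path}

For $m>0$ define the smoothed absolute value
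\[
 \phi_m(r)=|r|-m\log(1+|r|/m),\qquad
 \phi_m'(r)=\frac{r}{m+|r|},\qquad \phi_m''(r)=\frac{m}{(m+|r|)^2},
\]
and put $F_\mu(x)=c^\top x+\sum_i\phi_{\mu w_i}(r_i(x))$. A \emph{phase} with parameter $\mu$ lowers the smoothing from $\mu$ to $\mu/2$ through the values $\mu_t=\mu(1-t/(2T))$, $0\le t\le T$. Let $z_t$ be a minimizer of $F_{\mu_t}$ over $\Z$.

\subsection{Measuring movement along the path}

Within a phase, define the \emph{scale} of a row, the relative change of its residual, and a distance:
\begin{gather*}
 \rho_i(x)=\mu w_i+|r_i(x)|,\qquad
 \Delta_i(x,x')=\frac{|r_i(x)-r_i(x')|}{\min\{\rho_i(x),\rho_i(x')\}},\\
 \dist(x,x')^2=\sum_i\pi_i\min\{1,\log(1+\Delta_i(x,x'))\}^2 .
\end{gather*}
We have $\rho_i(x')\le(1+\Delta_i(x,x'))\rho_i(x)$. It follows that
\begin{equation}\label{eq:submult}
 1+\Delta_i(x,x'')\le(1+\Delta_i(x,x'))(1+\Delta_i(x',x'')),
\end{equation}
so $\dist$ satisfies the triangle inequality. We will also use
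\begin{equation}\label{eq:compare}
 (\log2)\min\{1,\Delta\}\le\min\{1,\log(1+\Delta)\}\le\min\{1,\Delta\},
\end{equation}
and its consequence $\pi\{i:\Delta_i(x,x')>\vartheta\}\le3\dist(x,x')^2/\vartheta^2$ for $0<\vartheta\le1$.

\begin{proposition}\label{prop:path}
For every $t$ we have $f(z_t)\le\min_\Z f+\mu N$. For $0\le\tau<t\le T$,
\[
 \sum_i\pi_i\frac{\Delta_i(z_\tau,z_t)^2}{1+\Delta_i(z_\tau,z_t)}\le2\Big(\frac{t-\tau}{T}\Big)^2 .
\]
In particular, $\dist(z_\tau,z_t)\le2(t-\tau)/T$.
\end{proposition}

\subsection{Finding the rows that have moved}

By Proposition~\ref{prop:path}, during a fraction $\eta$ of a phase only a mass $O(\eta^2)$ of the rows changes by a constant factor. The difficulty is to find these rows without reading the rest.

\begin{definition}[search structure]\label{def:search}
A \emph{search structure} stores positive scales $\bar\rho_i$. It is initialized in $\tO(N+\poly(d))$ time, and $\bar\rho_i$ can be changed in $\tO(s_i)$ time. On a query $(h,\eta)$ it returns the set $\{i:|a_i^\top h|>\theta\bar\rho_i\}$. The query is \emph{$\eta$-short} if $\|h\|_2\le2M$ and there is an $x\in\Z$ such that
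\[
 \frac78\le\frac{\rho_i(x)}{\bar\rho_i}\le\frac98\ \text{ for all }i,
 \qquad
 \sum_i\pi_i\min\Big\{1,\frac{|a_i^\top h|}{\rho_i(x)}\Big\}^2\le36\eta^2 .
\]
\end{definition}

A phase will make $1/\eta$ short queries for each $\eta\in\{1,1/2,\dots,1/T\}$. Input-sparsity time follows if each costs $\tO(\eta N+\poly(d))$.

\section{Our Main Algorithm}

We now describe the three parts of Algorithm~\ref{alg:main}.

First, each row has a stored residual $\bar r_i$, a stored scale $\bar\rho_i=\mu w_i+|\bar r_i|$, and a stored slope $\bar y_i=\bar r_i/\bar\rho_i$. We maintain the vector $\sum_i\bar y_ia_i$. To \emph{reset} a row is to replace $\bar r_i$ by its current residual. Resets will keep the invariant
\begin{equation}\label{eq:fresh}
 |r_i(x_t)-\bar r_i|\le\bar\rho_i/8\qquad\text{for all }i .
\end{equation}

Second, we maintain the rows that might move a long way in one step. Let $2^{\ell_*}=T^{2/3}$. For each level $0\le\ell\le\ell_*$, scores $\Lambda^{(\ell)}$ are rebuilt every $T/2^\ell$ steps by Lemma~\ref{lem:lev}, with the scales stored at that time and $\alpha_\ell=4^{-\ell}/P$. In terms of the current stored scales, let
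\begin{equation}\label{eq:lists}
 U_{-1}=[n],\qquad U_\ell=\{i\in U_{\ell-1}:\Lambda_i^{(\ell)}>2P^3\bar\rho_i\},\qquad U=U_{\ell_*}.
\end{equation}
Rebuilding level $\ell$ reads only the rows of $U_{\ell-1}$, besides the samples in Lemma~\ref{lem:lev}.

Third, we form the problem that produces $x_{t+1}$. Write $\phi_i=\phi_{\mu_{t+1}w_i}$. For $i\notin U$, let $\tilde\phi_i$ agree with $\phi_i$ on $I_i=[\bar r_i-\bar\rho_i/2,\bar r_i+\bar\rho_i/2]$ and continue along its tangent lines outside $I_i$. Put
\[
 e_i(x)=\tilde\phi_i(r_i(x))-\tilde\phi_i(r_i(x_t))-\bar y_ia_i^\top(x-x_t)\quad(i\notin U),\qquad e_i=0\quad(i\in U).
\]
Let $\delta=1/(1800T^2)$ and $k=\lceil P/\delta^2\rceil$. Draw $i_1,\dots,i_k$ independently from $\pi$, and define the convex function
\begin{equation}\label{eq:sampled}
 \widehat F(x)=\Big(c+\sum_{i\notin U}\bar y_ia_i\Big)^{\!\top}x+\sum_{i\in U}\phi_i(r_i(x))+\frac1k\sum_{j=1}^k\frac{e_{i_j}(x)}{\pi_{i_j}} .
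\end{equation}

\begin{algorithm}[tb]
\caption{\alg}\label{alg:main}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} $A,b,c,\Z,M,\epsilon$ and a search structure.
\STATE {\bfseries Output:} A point $\hat x\in\Z$ with $f(\hat x)\le\min_\Z f+\epsilon$.
\STATE Set $x_0=0$ and $\mu=2dM^2T$.
\LOOP
 \STATE Reset all rows at $x_0$ and initialize the search structure.
 \FOR{$t=0,\dots,T-1$}
  \STATE For $\ell=0,\dots,\ell_*$, if $T/2^\ell$ divides $t$, rebuild $\Lambda^{(\ell)}$ and $U_\ell$.
  \STATE Use the ellipsoid method to find $x_{t+1}\in\Z$ with $\widehat F(x_{t+1})\le\min_\Z\widehat F+\delta\mu N$.
  \STATE For each $j\ge0$ such that $2^j$ divides $t+1$, query $(x_{t+1}-x_{t+1-2^j},\,2^j/T)$.
  \STATE Reset all reported rows at $x_{t+1}$. Update $\sum_i\bar y_ia_i$, the sets \eqref{eq:lists} and the search structure.
 \ENDFOR
 \STATE If $3\mu N\le\epsilon$, {\bf return} $x_T$. Otherwise set $x_0\gets x_T$ and $\mu\gets\mu/2$.
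\ENDLOOP
\end{algorithmic}
\end{algorithm}

\subsection{Main results for $\ell_1$ regression and linear programming}

Call $\hat x\in\Z$ an \emph{$\epsilon$-solution} if $f(\hat x)\le\min_\Z f+\epsilon$. Proofs are in Appendix~\ref{app:proofs}.

\begin{theorem}\label{thm:smooth}
On a $\sigma$-perturbed instance, \alg returns an $\epsilon$-solution in time
\[
 \tO\big(\nnz(A)/\sigma+\poly(d)\big)
\]
with probability at least $0.9$ over the perturbation and its own random choices. The polynomial does not depend on $\sigma$ or on the sparsity pattern.
\end{theorem}

The accuracy refers to the perturbed instance itself, and $\epsilon$ may be far smaller than $\sigma$. An algorithm can also add the noise on its own. This gives a guarantee for all inputs, in the componentwise sense of Oettli and Prager~\cite{OP64}.

\begin{corollary}\label{cor:back}
For every instance and every $\sigma\in(0,1/2]$, one can compute a matrix $\widetilde A$ with $|\widetilde A_{ij}-A_{ij}|\le\sigma|A_{ij}|$ for all $i,j$, and an $\epsilon$-solution of \eqref{eq:main} for $\widetilde A$, in time $\tO(\nnz(A)/\sigma+\poly(d))$ with probability at least $0.9$.
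\end{corollary}

\begin{theorem}\label{thm:worst}
On every instance, with probability at least $0.9$, \alg returns an $\epsilon$-solution in time $\tO\big(\sqrt{nd\cdot\nnz(A)}+\poly(d)\big)$.
\end{theorem}

\begin{corollary}\label{cor:lp}
Suppose that $\min\{c^\top x:Ax\le b,\ x\in\Z\}$ is feasible, with value $\mathrm{OPT}$. Under the hypotheses of either theorem, and with the same time and probability bounds, one can find $\hat x\in\Z$ with
\[
 c^\top\hat x\le\mathrm{OPT}+\epsilon,\qquad\sum_i\max\{a_i^\top\hat x-b_i,0\}\le\epsilon .
\]
\end{corollary}

\noindent{\bf Remark.} If the average row has $s$ nonzeros, the leading term in Theorem~\ref{thm:worst} is $n\sqrt{sd}$. This saves a factor $\sqrt s$ over~\cite{LS15} and a factor $\sqrt{d/s}$ over~\cite{BLL21}. At $s=\sqrt d$ both of those give $nd$, while ours gives $nd^{3/4}$.

\subsection{The choice of the search structure}

\paragraph{Hashing rows.} A signed sum of many rows can be tested with one inner product. Such a sum is dense, so this pays off only for very short queries.

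\begin{proposition}\label{prop:hash}
There is a search structure that answers an $\eta$-short query in time $\tO(\min\{N,(\eta^2n+1)d\})$. On any sequence of operations that is independent of its random choices, each answer is correct with high probability.
\end{proposition}

\paragraph{Sampling entries.} To exploit sparsity, we read an entry with probability proportional to its contribution to the relative change of its row.

\begin{proposition}\label{prop:entry}
There is a search structure that answers each query correctly with high probability, even if the queries are adaptive. Outside the failure event, its expected time on an $\eta$-short query is
\[
 \tO\Big(d+\eta^2N+\sum_iw_i\min\Big\{1,\frac{\|a_i\circ h\|_2}{\bar\rho_i}\Big\}\Big).
\]
\end{proposition}

Shortness controls $|a_i^\top h|$, whereas this cost involves $\|a_i\circ h\|_2$. Noise makes the two comparable on average. The comparison has to hold uniformly, because the path depends on the noise.

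\begin{proposition}\label{prop:noise}
For a $\sigma$-perturbed instance, with probability at least $0.99$, the following holds in every phase, for all $\|x\|_2\le M$ and $\|h\|_2\le2M$:
\[
 \sum_iw_i\min\Big\{1,\frac{\|a_i\circ h\|_2}{\rho_i(x)}\Big\}
 \le O\Big(\frac L\sigma\Big)\Big(\sum_iw_i\min\Big\{1,\frac{|a_i^\top h|}{\rho_i(x)}\Big\}+d^2L\Big).
\]
\end{proposition}

\subsection{Complexities}

Everything other than the queries takes input-sparsity time in the worst case.

\begin{proposition}\label{prop:reduction}
Run Algorithm~\ref{alg:main} on any instance, with all queries answered correctly. With probability at least $0.99$:
\begin{compactitem}
\item it returns an $\epsilon$-solution after $O(L)$ phases;
\item every query $(h,\eta)$ is $\eta$-short;
\item its running time, apart from answering queries, is $\tO(\nnz(A)+\poly(d))$.
\end{compactitem}
\end{proposition}

\section{Connection with Coreset Methods}

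A coreset approximates the objective at every point. The hinge loss example of~\cite{YCRM16} shows that sensitivity sampling can need exponentially many rows for this. Our sample \eqref{eq:sampled} has an easier task: it approximates only the error of a linear model, and only near the current iterate. A row that is decisive elsewhere is never required to appear in the sample. It enters $U$ when the path comes near its kink.

\subsection{Limitations of our approach}

The dependence on $1/\sigma$ multiplies $\nnz(A)$. Theorem~\ref{thm:smooth} therefore gives input-sparsity time only when $1/\sigma$ is polylogarithmic, and it improves on Theorem~\ref{thm:worst} only when $\sigma\gg\sqrt{\nnz(A)/(nd)}$. It also requires $b$ to be fixed before the noise is drawn. We have not tried to lower the degree of the additive polynomial, we do not analyze bit complexity, and we make no claim about practical performance.

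\section{Conclusion}

Preconditioning and weighted sampling, applied locally along a central path, give high-precision solvers for $\ell_1$ regression, the hinge loss and linear programming. Under constant relative noise they run in input-sparsity time. By Proposition~\ref{prop:reduction}, the same would hold in the worst case given a search structure that answers $\eta$-short queries in time $\tO(\eta\nnz(A)+\poly(d))$ on every matrix.

\appendix
\section{Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:lev}}

Put $v_j=a_j/\bar\rho_j$ and $k_0=\lfloor1/(10\alpha)\rfloor$. A \emph{sample} $S$ consists of $k_0$ independent draws from $\pi$. Apply (F2) to $\{v_j\}_{j\in S}$ to obtain a subset $B$. For a vector $a$, define $\Lambda_S(a)=\sqrt d\,\|u\|_2$ if $a=\sum_{j\in B}u_jv_j$, and $\Lambda_S(a)=\infty$ if $a$ is outside the span.

Draw an odd number $O(\log(nT))$ of independent samples. For each, compose the linear map $a\mapsto u$ with a Gaussian Johnson--Lindenstrauss matrix with $O(\log(nT))$ rows. Also draw a Gaussian vector orthogonal to the span, which detects almost surely whether $a_i$ lies outside it. With high probability this gives, for every $i$, a number in $[\Lambda_S(a_i),2\Lambda_S(a_i)]$ in $\tO(s_i)$ time. Let $\Lambda_i$ be the median of these numbers over the samples. The construction takes $\poly(d,L)$ time because $k_0\le T^2$.

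\paragraph{Part (a).}
Let $\Lambda_i^*$ be the least $\lambda\in[0,\infty]$ with $\Pr_S[\Lambda_S(a_i)\le\lambda]\ge1/5$. Then $\Pr_S[\Lambda_S(a_i)<\Lambda_i^*]\le1/5$. By a Chernoff bound, $\Lambda_i\ge\Lambda_i^*$ for all $i$ with high probability. This event does not involve $h$ or $q$.

Now let $h$ and $q$ satisfy the hypothesis. A random sample avoids $\{j:|v_j^\top h|>q\}$ with probability at least $9/10$. Hence for each $i$ there exists a sample $S$ that avoids this set and has $\Lambda_S(a_i)\le\Lambda_i^*$. If $\Lambda_i^*<\infty$, this sample gives $|a_i^\top h|\le q\|u\|_1\le q\Lambda_i^*\le q\Lambda_i$. Otherwise there is nothing to prove.

\paragraph{Part (b).}
Say that $B$ \emph{covers} row $j$ if $v_j$ is a combination of $\{v_l\}_{l\in B}$ with coefficients in $[-2,2]$. Fix at most $d$ positions of a sample and condition on their draws. If these draws leave a mass greater than $\beta$ uncovered, they cover all the other draws with probability at most $e^{-\beta(k_0-d)}$. There are at most $(k_0+1)^d$ choices of positions. So with high probability every sample leaves a mass at most $\beta=O(d\log(nT)/k_0)$ uncovered. (This is trivial when $k_0<2d$.)

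A covered row has $\Lambda_S(a_i)\le2d\bar\rho_i$. A row with $\Lambda_i>4d\bar\rho_i$ is therefore uncovered by at least half of the samples. Such rows have mass at most $2\beta\le P\alpha$, and $4d\le P$. \qed

\subsection{Proof of Proposition~\ref{prop:path}}

For any index $\tau$, write $m_i=\mu_\tau w_i$, $r_i=r_i(z_\tau)$ and $y_i=r_i/(m_i+|r_i|)$. By first-order optimality, $z_\tau$ minimizes $c^\top x+\sum_iy_ir_i(x)$ over $\Z$. This function is at most $f$, because $|y_i|\le1$. At $z_\tau$ it is less than $f$ by $\sum_im_i|r_i|/(m_i+|r_i|)\le\mu N$. This proves the first claim.

For $t>\tau$, let $r_i'$ and $y_i'$ be the corresponding quantities at $z_t$. Put $\gamma=1-\mu_t/\mu_\tau$, so that $\gamma\le\min\{1/2,(t-\tau)/T\}$. Adding the two optimality conditions gives
\[
 \sum_i(y_i-y_i')(r_i-r_i')\le0 .
\]
Define
\[
 y_i''=\frac{r_i'}{m_i+|r_i'|},\qquad u_i=\frac{|r_i-r_i'|}{m_i+|r_i'|},\qquad D_i=\frac{(r_i-r_i')^2}{(m_i+|r_i|)(m_i+|r_i'|)} .
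\]
Direct subtraction gives $|y_i'-y_i''|\le\gamma m_i/(m_i+|r_i'|)$. It also gives $(y_i-y_i'')(r_i-r_i')\ge m_iD_i$, with equality when $r_i$ and $r_i'$ have the same sign. Since $m_i$ is proportional to $\pi_i$, we obtain
\[
 \sum_i\pi_iD_i\le\gamma\bar u,\qquad\text{where }\bar u=\sum_i\pi_iu_i .
\]
Now $D_i\ge u_i^2/(1+u_i)$, which is convex in $u_i$. Jensen's inequality gives $\bar u^2/(1+\bar u)\le\gamma\bar u$, and so $\bar u\le2\gamma$. Thus $\sum_i\pi_iD_i\le2\gamma^2$.

Because $m_i\le\mu w_i$, we have $D_i\ge\Delta_i^2/(1+\Delta_i)$ for $\Delta_i=\Delta_i(z_\tau,z_t)$. This proves the second claim. The last follows from \eqref{eq:compare} and $\min\{1,\Delta\}^2\le2\Delta^2/(1+\Delta)$. \qed

\subsection{Proof of Proposition~\ref{prop:reduction}}

There are $O(L)$ phases. We assume that all calls to Lemma~\ref{lem:lev} succeed, and that \eqref{eq:uniform} below holds at every step. Each of these events uses fresh randomness and holds with high probability given the past, so they all hold with probability at least $0.99$.

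We show by induction that at every time $t$ both \eqref{eq:fresh} and
\begin{equation}\label{eq:central}
 \dist(x_t,z_t)\le1/T
\end{equation}
hold, with $1/(2T)$ in place of $1/T$ when $t\ge1$. In the first phase, any two points of $\Z$ have $\Delta_i\le2\sqrt dM^2/\mu\le1/T$. In a later phase we take $z_0$ to be the previous $z_T$, and halving $\mu$ at most doubles $\dist$. So \eqref{eq:central} holds at $t=0$, and \eqref{eq:fresh} holds there because all rows are reset. Assume both up to time $t$.

\paragraph{Movement of the iterates.}
For $\tau<t$, Proposition~\ref{prop:path} and \eqref{eq:central} give
\begin{equation}\label{eq:move}
 \dist(x_\tau,x_t)\le4(t-\tau)/T .
\end{equation}
Suppose $\Delta_i(x_\tau,x_t)>P^2$. By \eqref{eq:submult}, either $\Delta_i(x_\tau,z_\tau)>1$, or $\Delta_i(x_t,z_t)>1$, or $\Delta_i(z_\tau,z_t)>P^2/8$. Markov's inequality and Proposition~\ref{prop:path} then give
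\begin{equation}\label{eq:tail}
 \pi\{i:\Delta_i(x_\tau,x_t)>P^2\}\le\frac6{T^2}+\frac{32}{P^2}\Big(\frac{t-\tau}{T}\Big)^2 .
\end{equation}

\paragraph{The rows that are kept exactly.}
Write $\|h\|_*=\max_{i\notin U}|a_i^\top h|/\bar\rho_i$. We claim that
\begin{gather}
 \pi(U_\ell)\le2\cdot4^{-\ell}\quad\text{for all }\ell,\label{eq:size}\\
 \dist(x_t,x)\le4/T\quad\Longrightarrow\quad\|x-x_t\|_*\le1/8 .\label{eq:safe}
\end{gather}
Fix a level $\ell$. Let $\tau$ be the time of its last rebuild, and let $\bar\rho_i^{\,\rm old}$ be the scales stored then. Let $J=\{i:\Delta_i(x_\tau,x_t)>P^2\}$. We have $t-\tau\le T/2^\ell$ and $\alpha_\ell\ge T^{-4/3}/P$, so \eqref{eq:tail} gives $\pi(J)\le\alpha_\ell/2$. For $i\notin J$, applying \eqref{eq:fresh} at times $\tau$ and $t$ shows that $\bar\rho_i$ and $\bar\rho_i^{\,\rm old}$ differ by a factor of at most $\frac97(1+P^2)\le2P^2$. A row of $U_\ell\setminus J$ therefore has $\Lambda_i^{(\ell)}>P\bar\rho_i^{\,\rm old}$. Lemma~\ref{lem:lev}(b) gives \eqref{eq:size}.

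For \eqref{eq:safe}, put $h=x-x_t$ and $\vartheta=1/(48P^5)$. The rows with $\Delta_j(x_t,x)>\vartheta$ have mass at most $48/(T\vartheta)^2$. This is at most $\alpha_\ell/2$, since $T\ge P^{20}$. Every other row $j\notin J$ satisfies
\[
 |a_j^\top h|\le\vartheta\rho_j(x_t)\le3P^2\vartheta\,\bar\rho_j^{\,\rm old} .
\]
By Lemma~\ref{lem:lev}(a), $|a_i^\top h|\le3P^2\vartheta\Lambda_i^{(\ell)}$ for all $i$. If $i\notin U$, then $\Lambda_i^{(\ell)}\le2P^3\bar\rho_i$ at some level $\ell$. Hence $|a_i^\top h|\le6P^5\vartheta\bar\rho_i=\bar\rho_i/8$.

\paragraph{The problem before sampling.}
Let $z=z_{t+1}$. Put $\tilde\phi_i=\phi_i$ for $i\in U$, and let $\widetilde F(x)=c^\top x+\sum_i\tilde\phi_i(r_i(x))$. Since $\dist(x_t,z)\le3/T$, \eqref{eq:safe} and \eqref{eq:fresh} give $|r_i(z)-\bar r_i|\le\bar\rho_i/4$ for $i\notin U$. So $\widetilde F$ agrees with $F_{\mu_{t+1}}$ near $z$, and $z$ minimizes $\widetilde F$ over $\Z$.

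Moreover, for every $i$, on the interval $|r-r_i(z)|\le\rho_i(z)/5$ we have
\[
 \tilde\phi_i''(r)=\phi_i''(r)\ge\frac{\mu w_i}{3\rho_i(z)^2}.
\]
Let $u_i=|r_i(x)-r_i(z)|/\rho_i(z)$. By convexity, $\tilde\phi_i(r_i(x))$ exceeds the tangent at $r_i(z)$ by at least $\frac16\mu w_i\min\{1/5,u_i\}^2$. Also $\min\{1,\Delta_i(x,z)\}\le5\min\{1/5,u_i\}$. Summing over $i$ and using the optimality of $z$,
\begin{equation}\label{eq:growth}
 \widetilde F(x)-\widetilde F(z)\ge\frac{\mu N}{150}\dist(x,z)^2\qquad(x\in\Z).
\end{equation}

\paragraph{The sampling error.}
Let $i\notin U$, $m=\mu w_i$ and $r\in I_i$, so that $m+|r|\ge\bar\rho_i/2$. Then $|\phi_i'(r)-\phi_m'(r)|\le m/\bar\rho_i$ and $|\phi_m'(r)-\bar y_i|\le2m/\bar\rho_i$. Thus $|\tilde\phi_i'-\bar y_i|\le3\mu w_i/\bar\rho_i$ on all of $\R$. It follows that $e_i/\pi_i$ is $3\mu N$-Lipschitz in the seminorm $\|\cdot\|_*$. It also vanishes at $x_t$.

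Let $\mathcal C=\{x\in\Z:\|x-x_t\|_*\le1/4\}$. On this set $|e_i/\pi_i|\le\mu N$, and the set has a $(\delta/12)$-net of size $O(1/\delta)^d$ in $\|\cdot\|_*$. The expectation of $\widehat F$ is $\widetilde F+\kappa$ for a constant $\kappa$. Hoeffding's inequality on the net, with $k\ge P/\delta^2$, gives with high probability
\begin{equation}\label{eq:uniform}
 \sup_{x\in\mathcal C}|\widehat F(x)-\widetilde F(x)-\kappa|\le\delta\mu N .
\end{equation}

Consider the segment from $z$ to $x_{t+1}$. It starts in $\mathcal C$, and by convexity all its points satisfy $\widehat F(x)\le\widehat F(z)+\delta\mu N$. If such a point lies in $\mathcal C$, then $\widetilde F(x)\le\widetilde F(z)+3\delta\mu N$. By \eqref{eq:growth} it has $\dist(x,z)\le1/(2T)$, and then \eqref{eq:safe} gives $\|x-x_t\|_*\le1/8$. By continuity, the segment never leaves $\mathcal C$. This proves \eqref{eq:central} at time $t+1$, with $1/(2T)$. It also shows that $r_i(x_{t+1})\in I_i$ for $i\notin U$, so that
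\begin{equation}\label{eq:value}
 F_{\mu_{t+1}}(x_{t+1})\le F_{\mu_{t+1}}(z_{t+1})+3\delta\mu N .
\end{equation}

\paragraph{The queries and the stored residuals.}
Consider a query with $h=x_{t+1}-x_\tau$ and $\eta=(t+1-\tau)/T$. The stored scales satisfy \eqref{eq:fresh} for $x_t$, and
\[
 |a_i^\top h|/\rho_i(x_t)\le\Delta_i(x_\tau,x_t)+\Delta_i(x_t,x_{t+1}) .
\]
The bound \eqref{eq:move} now holds up to time $t+1$. With \eqref{eq:compare}, it shows that the sum in Definition~\ref{def:search}, for $x=x_t$, is at most $(4\eta/\log2)^2\le36\eta^2$. So the query is $\eta$-short.

Suppose row $i$ is not reset at time $t+1$, and was last reset at time $t_0$. The interval $[t_0,t+1]$ splits into at most $2\log_2T$ dyadic intervals. Each was queried, with the present value of $\bar\rho_i$, and $i$ was not reported. Hence $|r_i(x_{t+1})-\bar r_i|\le2\theta\bar\rho_i\log_2T=\bar\rho_i/8$. This proves \eqref{eq:fresh} at time $t+1$ and completes the induction.

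\paragraph{Accuracy of the output.}
In the last phase, let $x=x_T$, $z=z_T$, $m_i=\mu_Tw_i$, and $u_i=|r_i(x)-r_i(z)|/(m_i+|r_i(z)|)$. We have $\phi_{m_i}''(r)\ge m_i/(m_i+|r_i(z)|+|r-r_i(z)|)^2$. Integrating twice, and using the optimality of $z$ and \eqref{eq:value},
\[
 \sum_im_i\big(u_i-\log(1+u_i)\big)\le F_{\mu_T}(x)-F_{\mu_T}(z)\le3\delta\mu N .
\]
Recall that $f=F_{\mu_T}+\sum_im_i\log(1+|r_i|/m_i)$. Since $\log(1+u)\le1+u-\log(1+u)$ for $u\ge0$,
\[
 f(x)-f(z)\le3\delta\mu N+\sum_im_i\log(1+u_i)\le(1+6\delta)\mu N .
\]
Proposition~\ref{prop:path} now gives $f(x)-\min_\Z f\le3\mu N\le\epsilon$.

\paragraph{Running time of a phase.}
Initialization costs $\tO(N+\poly(d))$, and building all the score structures costs $\poly(d,L)$. Level $\ell$ is rebuilt $2^\ell$ times. By \eqref{eq:size}, each rebuild tests the rows of $U_{\ell-1}$ in $\tO(4^{-\ell}N)$ time. These costs sum to $\tO(N)$.

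An $\eta$-short query reports rows of mass $O(\eta^2/\theta^2)$. Resetting row $i$, including retesting it at every level, costs $\tO(s_i)$. There are $1/\eta$ queries for each $\eta$, so the resets cost $\tO(N)$.

Finally, $|U|\le N\pi(U)\le2NT^{-4/3}$. The function $\widehat F$ is $e^{O(L)}$-Lipschitz and $\mu\ge\epsilon/(6N)$. So the ellipsoid method takes $(|U|+k)\poly(d,L)$ time, for a polynomial whose degree does not depend on $C_0$. Over $T$ steps this is $(NT^{-1/3}+Tk)\poly(d,L)$, which is $O(N)+\poly(d,L)$ when $C_0$ is large enough. \qed

\subsection{Proof of Proposition~\ref{prop:hash}}

If $\eta^2nd>N$, compute $Ah$ directly. For each other value $\eta\in\{1,1/2,\dots,1/T\}$, keep the following structure.

Put $u_i=a_i^\top h/\bar\rho_i$. Since $\pi_i\ge1/(2n)$, an $\eta$-short query has $\sum_i\min\{1,u_i^2\}\le K$, where $K=O(\eta^2n+1)$. Hash the rows independently into $B=O(K\theta^{-2}\log(2n))$ buckets, and give them independent random signs. For each bucket and each bit position of the row index, store two vectors in $\R^d$: the signed sums of $a_i/\bar\rho_i$ over the rows of the bucket whose bit is $0$, and over those whose bit is $1$. Initialization takes $\tO(N+Bd)=\tO(N+d)$ time, and changing $\bar\rho_i$ takes $\tO(s_i)$ time.

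On a query, multiply all stored vectors by $h$. In each bucket, form a candidate index by choosing at each bit position the side with the larger absolute value. Check each candidate exactly. This takes $\tO(Bd)$ time.

Fix $i$ with $|u_i|>\theta$. With probability at least $3/4$, the other rows of its bucket have $\sum_j\min\{1,u_j^2\}\le4K/B<1$, and hence $\sum_ju_j^2\le4K/B$. Given this, Chebyshev's inequality and a union bound show that with probability at least $3/4$ they contribute less than $\theta/2$ to each of the $O(\log(2n))$ sums of the bucket. In that case the candidate is $i$. With $O(\log(nT))$ independent copies, all such rows are found with high probability. \qed

\subsection{Proof of Proposition~\ref{prop:entry}}

For each column $j$, keep its nonzero entries in a balanced search tree with keys $\sqrt{s_i}\,|A_{ij}|/\bar\rho_i$. Changing $\bar\rho_i$ changes $s_i$ keys. Let $\Gamma$ be a large constant times $\sqrt{\log(nT)}/\theta$. On a query $h$, define
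\[
 p_{ij}=\min\big\{1,\Gamma\sqrt{s_i}\,|A_{ij}h_j|/\bar\rho_i\big\} .
\]
Draw fresh independent uniform variables $V_1,\dots,V_d\in(0,1)$. Use the trees to list the entries with $p_{ij}\ge V_j$, and accumulate
\[
 g_i=\sum_{j:\,p_{ij}\ge V_j}A_{ij}h_j/p_{ij} .
\]
A row with no listed entry has $g_i=0$ and is not visited. By Cauchy--Schwarz, the expected number of listed entries in row $i$ is at most $s_i\min\{1,\Gamma\|a_i\circ h\|_2/\bar\rho_i\}$.

Within a row the terms are independent, and $\E g_i=a_i^\top h$. A term with $p_{ij}\in\{0,1\}$ is deterministic. Each other term ranges over an interval of length $\bar\rho_i/(\Gamma\sqrt{s_i})$. Hoeffding's inequality gives
\[
 \Pr\big[|g_i-a_i^\top h|>\theta\bar\rho_i/4\big]\le2e^{-\theta^2\Gamma^2/8} ,
\]
so with high probability no row has such an error.

Now compute $a_i^\top h$ exactly for the rows with $|g_i|\ge\theta\bar\rho_i/2$. These include all rows that must be reported. Each of them has $|a_i^\top h|\ge\theta\bar\rho_i/4$, so for an $\eta$-short query their mass is $O(\eta^2/\theta^2)$. The exact checks cost $\tO(\eta^2N)$. \qed

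\subsection{Proof of Proposition~\ref{prop:noise}}

\paragraph{One row.}
Fix $\mu$, $x$ and $h$. Let $H_i=\|a_i^0\circ h\|_2$, where $a_i^0$ is the unperturbed row. Then $\|a_i\circ h\|_2\le\frac32H_i$. Define
\[
 X_i=\min\{1,H_i/\rho_i(x)\},\qquad Y_i=\min\{1,|a_i^\top h|/\rho_i(x)\},\qquad R_i=\E\rho_i(x).
\]
If $H_i=0$, then $X_i=0$ and \eqref{eq:onerow} below is trivial, so assume $H_i>0$. Both $r_i(x)$ and $a_i^\top h$ are affine functions of a uniform point of a cube. They are therefore log-concave or constant.

The variable $a_i^\top h$ is a constant plus the symmetric variable $\sigma\sum_jA^0_{ij}h_j\xi_{ij}$. Symmetry and Khintchine's inequality give $\E|a_i^\top h|=\Omega(\sigma H_i)$. By (F1), $|a_i^\top h|=\Omega(\sigma H_i)$ with probability at least $3/4$. By Markov's inequality, $\rho_i(x)\le2R_i$ with probability at least $1/2$. The two events hold together with probability at least $1/4$, whatever their dependence. Hence
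\[
 \E Y_i=\Omega(\sigma)\min\{1,H_i/R_i\} .
\]

Next, $\Pr[\rho_i(x)\le t]=O(t/R_i)$ for all $t>0$. If $\mu w_i\ge R_i/2$, this holds because $\rho_i(x)\ge R_i/2$. Otherwise $\E|r_i(x)|\ge R_i/2$, and it follows from (F1). Therefore
\[
 \E X_i=\int_0^1\Pr[\rho_i(x)<H_i/u]\,du\le\frac1N+O\Big(\frac{H_i}{R_i}\Big)\int_{1/N}^1\frac{du}u .
\]
Since also $X_i\le1$, we conclude that
\begin{equation}\label{eq:onerow}
 \E X_i\le1/N+O(L/\sigma)\,\E Y_i .
\end{equation}

\paragraph{All rows and all points.}
The rows are independent, and $w_iX_i$ and $w_iY_i$ lie in $[0,2d]$. By Chernoff bounds, for any $\lambda\ge1$, with probability at least $1-2e^{-\lambda}$,
\[
 \sum_iw_iX_i\le2\sum_iw_i\E X_i+O(d\lambda),\qquad
 \sum_iw_i\E Y_i\le2\sum_iw_iY_i+O(d\lambda).
\]
Together with \eqref{eq:onerow}, this gives
\[
 \sum_iw_iX_i\le O(L/\sigma)\Big(\sum_iw_iY_i+d\lambda\Big).
\]
The $O(L)$ values of $\mu$ do not depend on the noise, and each is at least $\epsilon/(6N)$. So for every outcome of the noise, both sums are $e^{O(L)}$-Lipschitz in $(x,h)$ on the stated domain. A fixed net of size $e^{O(dL)}$ thus approximates both sums to within $1$. Take $\lambda$ to be a large constant times $dL$, and apply a union bound over the net and the values of $\mu$. \qed

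\subsection{Proofs of Theorems~\ref{thm:smooth} and~\ref{thm:worst} and the corollaries}

\paragraph{Theorem~\ref{thm:worst}.}
Use the structure of Proposition~\ref{prop:hash}. A correct answer is determined by the query and the stored scales. The run in which all answers are correct is therefore independent of the hash functions and signs. The actual run agrees with it up to the first wrong answer. By a union bound, the two runs are identical and the conclusions of Proposition~\ref{prop:reduction} hold with probability at least $0.98$. In one phase, the queries with parameter $\eta$ cost
\[
 \tO\big(\min\{N/\eta,\ \eta nd\}+d/\eta\big)\le\tO\big(\sqrt{Nnd}+Td\big).
\]
Sum over the $O(\log T)$ values of $\eta$ and the $O(L)$ phases.

\paragraph{Theorem~\ref{thm:smooth}.}
If $\sigma\le d^{-1/2}$, apply Theorem~\ref{thm:worst}, since $\sqrt{nd\cdot\nnz(A)}\le\sqrt d\,\nnz(A)\le\nnz(A)/\sigma$. Otherwise use the structure of Proposition~\ref{prop:entry}, and condition on the event of Proposition~\ref{prop:noise}. That event does not involve $c$ or $\Z$. For an $\eta$-short query, Cauchy--Schwarz gives
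\[
 \sum_iw_i\min\{1,|a_i^\top h|/\rho_i(x)\}\le6\eta N .
\]
So the query takes expected time $\tO((\eta N+d^2)/\sigma)$. A phase has $1/\eta$ such queries for each $\eta$. Up to the first failure of a high-probability event, the expected total time is therefore $\tO(N/\sigma+\poly(d))$, where we used $1/\sigma\le\sqrt d$. By Markov's inequality, the time exceeds $20$ times its expectation with probability at most $0.05$. The other failure probabilities add up to less than $0.05$.

\paragraph{Corollary~\ref{cor:back}.}
Double $M$, draw $\widetilde A$ as in Definition~\ref{def:pert} with $A^0=A$, and apply Theorem~\ref{thm:smooth}.

\paragraph{Corollary~\ref{cor:lp}.}
Let $G=3dM^2/\epsilon$ and $v(x)=\sum_i\max\{r_i(x),0\}$. Up to a constant, $c^\top x+Gv(x)$ is an instance of \eqref{eq:main} with data $\frac G2A$, $\frac G2b$ and $c+\frac G2\sum_ia_i$. Scaling preserves the form of a $\sigma$-perturbation, the linear term may depend on the noise, and $L$ changes by a constant factor. An $\epsilon$-solution satisfies $c^\top\hat x+Gv(\hat x)\le\mathrm{OPT}+\epsilon$. Since $c^\top x$ varies by at most $2\sqrt dM^2$ on $\Z$, we get $v(\hat x)\le(2\sqrt dM^2+\epsilon)/G\le\epsilon$. \qed

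\end{document}
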